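\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{Bernstein and Berry--Esseen inequalities with the true variance for locally dependent random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Bernstein and Berry--Esseen inequalities for sums of bounded random variables with a dependency graph. They involve the actual variance of the sum, the degree of the graph and the bound on the summands, but not the number of summands. In particular, sums of uniformly bounded $m$-dependent random fields on $\Z^d$ are asymptotically normal whenever their standard deviation $\sigma$ diverges, however slowly, with the optimal error $O(1/\sigma)$. For $d\ge2$ earlier criteria required $\sigma$ to grow at a prescribed rate with the number of summands. We also obtain a Lindeberg theorem and a version for non-commuting observables.
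\end{abstract}

\section{Introduction}

Let $V$ be a set with $N<\infty$ elements and let $(X_v)_{v\in V}$ be centered real random variables. We assume that a graph $G$ on $V$ is a \textbf{dependency graph} for this family: if $A,B\subset V$ are disjoint and no edge joins them, then $(X_v)_{v\in A}$ and $(X_v)_{v\in B}$ are independent. The integer $D\ge1$ is such that all degrees in $G$ are at most $D-1$. The basic example is an \textbf{$m$-dependent field}, where $V\subset\Z^d$, $m\ge1$, and two distinct sites are joined if their $\ell^\infty$-distance is at most $m$. No stationarity is assumed. We put
\[
S=\sum_{v\in V}X_v,\qquad \sigma^2=\Var S,
\]
and suppose that $\sigma>0$.

A sum of independent bounded variables is almost normal once $\sigma$ is large, whatever the number of terms. Under local dependence the covariances may cancel, and $\sigma^2$ may be far smaller than $\sum_v\Var X_v$. The known limit theorems for random fields and dependency graphs limit this cancellation by requiring $\sigma$ to be large in terms of $N$. The problem we study is whether such a requirement is needed. The following simplified form of our result shows that it is not. Here $\Phi$ is the standard normal distribution function and $\log x$ stands for $\max(1,\ln x)$.

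\begin{theo}[Inequalities with the true variance]\label{T:intro}
Assume that $|X_v|\le M$ for all $v$ and let $b=5300\,MD\log D$. Then
\begin{equation}\label{eq:bern}
\P(|S|\ge t)\le2\exp\left(-\frac{t^2}{2\sigma^2+2bt}\right),\qquad t>0,
\end{equation}
and
\begin{equation}\label{eq:BE}
\sup_{x\in\mathbb R}\big|\P(S\le\sigma x)-\Phi(x)\big|\le\frac{14\,b}{\sigma}.
\end{equation}
\end{theo}

\begin{rema}
Theorem \ref{T:main} is a stronger statement about cumulants. For $m$-dependent fields the logarithm disappears (Theorem \ref{T:field}). Unbounded summands are treated in Theorem \ref{T:lind} and non-commuting ones in Theorem \ref{T:quant}.
\end{rema}

One step of the proof resembles an idea of Lema\'nczyk \cite[Lemma 5.1]{L}, a finite-range form of Gordin's method \cite{Go}. For the one-dependent excursions of a Markov chain he replaces $X_i$ by
\[
X_i+\E(X_{i+1}|\F_i)-\E(X_i|\F_{i-1}).
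\]
The corrected terms are still finitely dependent, so they split into a few independent classes, and their variances already account for all cancellation. We likewise correct the sum over a block of vertices by the conditional expectation of the neighbouring terms. Without a linear order these corrections do not telescope, so the corrected blocks cannot be added up to give $S$. Our main step is to correct $S^2$ in the same way. It turns out that distant blocks change the conditional variance of $S$ additively and independently. Since a variance cannot be negative, the changes are summable, with total at most $\sigma^2$. This replaces $N$ by $\sigma^2$ in the usual estimate of cumulants.

Section 2 compares the result with earlier work and Section 3 fixes the notation. The general theorems are stated in Section 4 and proved in Section 7. In between we study corrected blocks (Section 5) and cumulants (Section 6). Two auxiliary lemmas, one combinatorial and one analytic, are proved in the Appendix.

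\section{Discussion of the main result}

The model for Theorem \ref{T:intro} is the following pair of classical estimates.

\begin{theo}[Bernstein, Berry--Esseen]
If the $X_v$ are independent and $|X_v|\le M$, then \eqref{eq:bern} holds with $b=M/3$, and the left-hand side of \eqref{eq:BE} is at most $M/\sigma$.
\end{theo}

Thus Theorem \ref{T:intro} has the classical form, including the exact Gaussian coefficient $2\sigma^2$. The factor $MD$ cannot be improved. Indeed, take independent variables with values $\pm M$ and repeat each of them $D$ times. Then $S$ has an atom of order $MD/\sigma$. The same example, with constant values on cubes, shows that Theorem \ref{T:field} has the optimal order in $m$, $M$ and $\sigma$. We do not know whether the factor $\log D$ is needed for general graphs of growing degree, and we have not optimized the constants.

The finite range of dependence is essential. Let $K\to\infty$. Take $\lfloor e^K\rfloor$ independent Bernoulli variables with parameter $e^{-K}$, center them, and form a sequence in which each is repeated $K$ times in a row. Its coefficients of absolute regularity satisfy $\beta(j)\le2e^{-j}$, and $\sigma\sim K\sim\ln N$. Nevertheless $S/\sigma$ converges to a centered Poisson law. Hence no argument based only on exponential decay of dependence can prove Theorem \ref{T:intro}.

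\medskip
For sequences the matter is well understood. Orey \cite{O} proved a Lindeberg theorem for $m$-dependent arrays under the condition $\sum_v\Var X_v=O(\sigma^2)$, and Janson \cite{J21} removed this condition by a martingale argument. The inequality of \cite{L} is of Bernstein type with the asymptotic variance. Dolgopyat and Hafouta \cite{DH} obtained the rate $O(1/\sigma)$ for uniformly elliptic inhomogeneous Markov chains; see also \cite{WH} for non-stationary mixing sequences. These results rely on the linear order of the index set.

For random fields and dependency graphs the literature is conveniently described by the cancellation ratio
\[
\Theta=\frac{NDM^2}{\sigma^2}\ge1.
\]
Janson \cite{J88} proved asymptotic normality when $(N/D)^{1/s}MD/\sigma\to0$ for some fixed $s$. For bounded $M$ and $D$ this means that $\sigma$ grows like a power of $N$. Stein's method gives the error $C\Theta MD/\sigma$, see Rinott \cite{R}. The bounds of \cite{CS,JL} allow unbounded summands, and involve sums of absolute moments divided by a power of $\sigma$. The Bernstein inequality of Janson \cite{J04} has a multiple of $D\sum_v\Var X_v$ in place of $\sigma^2$, and the cumulant bound of F\'eray, M\'eliot and Nikeghbali \cite{FMN} has $NDM^2$. The strongest consequence of earlier work known to us comes from combining \cite{FMN} with the method of Michelen and Sahasrabudhe \cite{MS} (see also \cite{EF}). It gives the error $C(MD/\sigma)\log\Theta$. For bounded $M$ and $D$ this still requires $\sigma/\log N\to\infty$, which is the threshold in the example above.

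To the best of our knowledge, Theorem \ref{T:intro} is the first result for general dependency graphs, or for $m$-dependent fields with $d\ge2$, which is free of $N$. The range it adds occurs naturally. If a stationary $m$-dependent field $(Y_v)$ has spectral density vanishing at the origin, then $\Var\sum_va_vY_v$ is at most a multiple of the Dirichlet energy of $(a_v)$. On $\Z^2$ this energy may diverge arbitrarily slowly for weights with $\max_v|a_v|=1$.

\section{Notation and basic properties}

We write $\dist$ for the distance in $G$ and put $\F_B=\sigma(X_v:v\in B)$. A \textbf{block} is a non-empty subset of $V$. Blocks at pairwise distance at least $2$ generate mutually independent $\sigma$-fields, by induction on their number. A ball of radius $j$ has at most $D^j$ vertices. The symbol $\|\cdot\|$ denotes the $L^\infty$ norm.

\subsection{Cumulants}

The joint cumulant of bounded variables $Y_1,\dots,Y_r$ is
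\begin{equation}\label{eq:cum}
\kappa(Y_1,\dots,Y_r)=\partial_{t_1}\cdots\partial_{t_r}\ln\E\big(e^{t_1Y_1}\cdots e^{t_rY_r}\big)\Big|_{t=0}.
\end{equation}
It is multilinear, and $\kappa_r(S)=\kappa(S,\dots,S)$ is the $r$th cumulant of $S$. Joint cumulants are characterized by the relations
\begin{equation}\label{eq:mc}
\E\prod_{i\in I}Y_i=\sum_\pi\prod_{P\in\pi}\kappa(Y_i:i\in P),
\end{equation}
where $\pi$ runs over the partitions of $I$.

\subsection{Spanning trees}

For $x=(x_1,\dots,x_r)\in V^r$ let $[x]=\{x_1,\dots,x_r\}$. Let $H_x$ be the graph on $\{1,\dots,r\}$ in which $i\ne j$ are joined if $\dist(x_i,x_j)\le1$. We denote by $T(x)$ the number of spanning trees of $H_x$, so that $T(x)=0$ when $H_x$ is disconnected. There are $r^{r-2}$ trees on $r$ labelled points. Hence for every index $i$ and every $v\in V$,
\begin{equation}\label{eq:count}
\sum_{x\in V^r:\ x_i=v}T(x)\le r^{r-2}D^{r-1}.
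\end{equation}
The next estimate is taken from \cite[Chapter 9]{FMN}. We reprove it in Appendix A, because we will also need it for non-commuting variables.

\begin{lema}[Tree bound]\label{L:tree}
If $\|X_v\|\le1$ for all $v$, then $|\kappa(X_{x_1},\dots,X_{x_r})|\le2^{r-1}T(x)$.
\end{lema}

\section{Main results}

\begin{theo}\label{T:main}
Assume that $|X_v|\le M$ for all $v$ and let $b=5300\,MD\log\min(D,\Theta)$. Then
\begin{equation}\label{eq:main}
|\kappa_r(S)|\le\frac{r!}{2}\,b^{r-2}\sigma^2,\qquad r\ge2,
\end{equation}
and the inequalities \eqref{eq:bern} and \eqref{eq:BE} hold.
\end{theo}

\begin{rema}
Theorem \ref{T:main} contains Theorem \ref{T:intro}. As explained in Section 2, the bound with $\log\Theta$ is essentially known. The new assertion is the bound with $\log D$.
\end{rema}

\begin{theo}\label{T:field}
For an $m$-dependent field on $V\subset\Z^d$ with $|X_v|\le M$, the inequalities \eqref{eq:bern}, \eqref{eq:BE} and \eqref{eq:main} hold with $b=6000\,d\,(3m)^dM$.
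\end{theo}

In particular, let $M$ and $D$ stay bounded and let the $X_v$ be centered versions of integer-valued variables. Then $S/\sigma$ is asymptotically standard normal if and only if $\sigma\to\infty$. The necessity holds because $S/\sigma$ lives on a lattice of span $1/\sigma$.

For unbounded summands we get the following extension of Janson's theorem \cite{J21}, which is the case $d=1$ of (ii).

\begin{theo}\label{T:lind}
For each $n$ let $(X_{n,v})_{v\in V_n}$ be a finite family of centered square integrable variables whose sum $S_n$ has variance $\sigma_n^2>0$. Suppose that either
\begin{enumerate}
\item[(i)] the family has a dependency graph with degrees at most $D_n-1$, and $\ell_n=D_n\log D_n$; or
\item[(ii)] the family is an $m_n$-dependent field in a fixed dimension $d$, and $D_n=\ell_n=m_n^d$.
\end{enumerate}
If for every $\varepsilon>0$
\begin{equation}\label{eq:lind}
\frac{D_n}{\sigma_n^2}\sum_{v\in V_n}\E X_{n,v}^2\mathbf 1_{\{|X_{n,v}|>\varepsilon\sigma_n/\ell_n\}}\longrightarrow0,
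\end{equation}
then $S_n/\sigma_n$ converges in distribution to $\mathcal N(0,1)$.
\end{theo}

Finally, let $\E$ be a state on a unital $C^*$-algebra and let $X_v$ be self-adjoint elements with $\E X_v=0$. Denote by $\A_B$ the unital $C^*$-subalgebra generated by $X_v$, $v\in B$. Call $G$ a dependency graph if $\dist(A,B)\ge2$ implies
\[
YY'=Y'Y\quad\text{and}\quad\E(YY')=\E Y\,\E Y'\qquad\text{for all }Y\in\A_A,\ Y'\in\A_B.
\]
The law of $S$ is its spectral measure in the state $\E$.

\begin{theo}\label{T:quant}
Theorem \ref{T:main} holds in this setting, with $M$ bounding the operator norms of the $X_v$.
\end{theo}

\begin{rema}
This applies to the energy of a local Hamiltonian in a product state, or in a state prepared from one by a circuit of bounded depth. The normal approximations in \cite{HMH,BC} are designed for a variance of order $N$, and the concentration bounds in \cite{An} use $N$ in place of the variance. The last two papers, however, also allow exponentially decaying correlations.
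\end{rema}

\section{Corrected blocks and conditional variances}

In this section the $X_v$ are bounded. For a block $B$ we define the \textbf{corrected block sum}
\[
Z_B=\E(S|\F_B)=\sum_{v\in B}X_v+\E\Big(\sum_{v:\ \dist(v,B)=1}X_v\ \Big|\ \F_B\Big).
\]
Its second order counterparts are
\[
Q_B=\Var(S|\F_B)-\sigma^2,\qquad q(B)=-\essinf Q_B.
\]
Thus $q(B)$ is the largest drop in the variance of $S$ that can be caused by observing $B$. Since $\E Q_B=-\E Z_B^2$, we have
\begin{equation}\label{eq:Zq}
0\le\E Z_B^2\le q(B).
\end{equation}

\begin{lema}[Additivity]\label{L:add}
Let $B_1,\dots,B_n$ be blocks at pairwise distance at least $4$ and let $\G=\F_{B_1\cup\dots\cup B_n}$. Then
\[
\Var(S|\G)=\sigma^2+\sum_{j=1}^nQ_{B_j}\qquad\text{a.s.}
\]
\end{lema}

\begin{proof}
For $u,w\in V$, possibly equal, write $c=\Cov(X_u,X_w)$ and $c(\mathcal H)=\Cov(X_u,X_w|\mathcal H)$. It is enough to prove
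\begin{equation}\label{eq:pair}
c(\G)-c=\sum_{j=1}^n\big(c(\F_{B_j})-c\big)
\end{equation}
and then sum over $u$ and $w$.

Say that a vertex touches $B_j$ if its distance from $B_j$ is at most $1$. Each vertex touches at most one of the blocks. Let $J$ be the set of those $j$ for which $u$ or $w$ touches $B_j$. The set $\{u,w\}\cup\bigcup_{j\in J}B_j$ is at distance at least $2$ from the union of the other blocks. Therefore $c(\G)=c(\F_{\bigcup_{j\in J}B_j})$, and $c(\F_{B_j})=c$ for $j\notin J$. This gives \eqref{eq:pair} if $|J|\le1$.

Otherwise $J=\{i,j\}$, where $u$ touches $B_i$ and $w$ touches $B_j$. The sets $B_i\cup\{u\}$ and $B_j\cup\{w\}$ are then at distance at least $2$, so they generate independent $\sigma$-fields. It follows that
\[
c=c(\F_{B_i})=c(\F_{B_j})=c(\F_{B_i\cup B_j})=0,
\]
and both sides of \eqref{eq:pair} vanish.
\end{proof}

The following two properties of $q$ are all that we will use.

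\begin{lema}[Sharing the variance]\label{L:share}
\leavevmode
\begin{enumerate}
\item[(a)] If $B_1,\dots,B_n$ are at pairwise distance at least $4$, then $\sum_jq(B_j)\le\sigma^2$.
\item[(b)] If $W$ is bounded, centered and $\F_B$-measurable, then
\[
|\E(S^2W)|\le2q(B)\|W\|,\qquad|\E(SW)|\le\sqrt{q(B)}\,\|W\|.
\]
\end{enumerate}
\end{lema}

\begin{proof}
(a) The variables $Q_{B_j}$ are independent. So for every $\delta>0$ the inequalities $Q_{B_j}<-q(B_j)+\delta$, $j\le n$, hold simultaneously with positive probability. By Lemma \ref{L:add}, $\sigma^2+\sum_jQ_{B_j}\ge0$ a.s. Hence $\sum_jq(B_j)\le\sigma^2+n\delta$, and we let $\delta\to0$.

(b) The variable $Y=\E(S^2|\F_B)-\sigma^2=Q_B+Z_B^2$ is centered and satisfies $Y\ge-q(B)$. Consequently $\E|Y|=2\E Y_-\le2q(B)$. As $W$ is centered, $\E(S^2W)=\E(YW)$, which gives the first bound. The second follows from $\E(SW)=\E(Z_BW)$ and \eqref{eq:Zq}.
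\end{proof}

\section{Bounds on cumulants}

Here we assume that $\|X_v\|\le1$, and we fix $r\ge3$ and $k=r-2$. The usual approach expands all $r$ copies of $S$ in $\kappa_r(S)$ and then takes absolute values, which destroys the cancellation. We keep two copies intact. Products are written in a fixed order for the sake of Section \ref{S:quant}.

\begin{lema}\label{L:mixed}
For every $y\in V^k$,
\[
|\kappa(S,X_{y_1},\dots,X_{y_k},S)|\le2^{2r-3}\sum_{u,w\in V}T(u,y,w)\,q([u,y,w]).
\]
\end{lema}

\begin{proof}
Denote the cumulant on the left by $\kappa$. If $T(u,y,w)=0$ for all $u,w$, then $\kappa=0$ by multilinearity and Lemma \ref{L:tree}. Otherwise fix $x=(u,y,w)$ with $T(x)\ge1$ and put $B=[x]$. We will show that $|\kappa|\le2^{2r-3}T(x)q(B)$.

Let $I=\{1,\dots,k\}$ and
\[
\rho_t=\frac{e^{t_1X_{y_1}}\cdots e^{t_kX_{y_k}}}{\E\big(e^{t_1X_{y_1}}\cdots e^{t_kX_{y_k}}\big)},\qquad
W_J=\Big(\prod_{i\in J}\partial_{t_i}\Big)\rho_t\Big|_{t=0},\quad J\subset I.
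\]
The $W_J$ are the Wick (Appell) products of the $X_{y_i}$. They are $\F_B$-measurable and $W_\emptyset=1$. Since $\E\rho_t=1$, they are centered for $J\ne\emptyset$. Differentiating in \eqref{eq:cum} with respect to the first and the last parameter gives $\E(S\rho_tS)-\E(S\rho_t)\E(\rho_tS)$. By the Leibniz rule and $\E S=0$,
\[
\kappa=\E(SW_IS)-\sum_{\emptyset\ne J\subsetneq I}\E(SW_J)\,\E(W_{I\setminus J}S).
\]
Lemma \ref{L:share}(b) now yields
\begin{equation}\label{eq:k1}
|\kappa|\le q(B)\sum_{J\subset I}\|W_J\|\,\|W_{I\setminus J}\|,
\end{equation}
where the terms $J=\emptyset$ and $J=I$ account for $\E(SW_IS)$.

Write the denominator of $\rho_t$ as the exponential of its logarithm and recall that the $X_v$ are centered. We get
\[
W_J=\sum_\pi\prod_{P\in\pi}\omega_P,
\]
where $\pi$ runs over the partitions of $J$, $\omega_{\{i\}}=X_{y_i}$, and $\omega_P=-\kappa(X_{y_i}:i\in P)$ for $|P|\ge2$. The singletons are multiplied in increasing order. By Lemma \ref{L:tree}, $\|\omega_P\|$ is at most $2^{|P|-1}$ times the number of trees in $H_y$ with vertex set $P$. Therefore
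\[
\|W_J\|\le\sum_\varphi2^{|\varphi|},
\]
where $\varphi$ runs over the forests in $H_y$ with vertex set $J$, and $|\varphi|$ is the number of edges.

Choosing $J$, a forest on $J$ and a forest on $I\setminus J$ is the same as choosing a forest $\varphi$ on $I$ and a subset of its $k-|\varphi|$ components. So the sum in \eqref{eq:k1} is at most $2^k$ times the number of forests in $H_y$ with vertex set $I$. The graph $H_x$ is connected and contains a copy of $H_y$, so each such forest is part of a spanning tree of $H_x$. A spanning tree has $2^{r-1}$ sets of edges. Thus there are at most $2^{r-1}T(x)$ forests, and $|\kappa|\le2^{k+r-1}T(x)q(B)$, as claimed.
\end{proof}

Next we split the blocks into well separated classes, which play the role of the residue classes in \cite{L}.

\begin{lema}\label{L:prelim}
We have
\[
|\kappa_r(S)|\le2e^2D^4\;r!\,(4eD)^{r-2}\sigma^2.
\]
\end{lema}

\begin{proof}
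Summing Lemma \ref{L:mixed} over $y$ gives
\begin{equation}\label{eq:k2}
|\kappa_r(S)|\le2^{2r-3}\sum_{(x,\tau)}q([x]),
\end{equation}
where the sum is over pairs consisting of $x\in V^r$ and a spanning tree $\tau$ of $H_x$.

Say that $(x,\tau)$ and $(x',\tau')$ conflict if $\dist([x],[x'])\le3$. In that case one of the $r$ entries of $x'$ is one of the at most $rD^3$ vertices within distance $3$ of $[x]$. By \eqref{eq:count}, each pair conflicts with at most
\[
\Lambda=r\cdot rD^3\cdot r^{r-2}D^{r-1}=r^rD^{r+2}
\]
pairs, itself included. A greedy colouring therefore divides all pairs into $\Lambda$ classes, so that distinct members of a class do not conflict. By Lemma \ref{L:share}(a), each class contributes at most $\sigma^2$ to the sum in \eqref{eq:k2}. Using $r^r\le e^rr!$ we obtain
\[
|\kappa_r(S)|\le\tfrac18(4e)^r\,r!\,D^{r+2}\sigma^2,
\]
which is the assertion.
\end{proof}

\section{Proofs of Theorems \ref{T:main}, \ref{T:field}, \ref{T:lind} and \ref{T:quant}}

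For bounded $D$, Lemma \ref{L:prelim} already has the required form. For large $D$ we will turn its prefactor $D^4$ into a logarithm by means of Lemma \ref{L:marc} from the Appendix. The other three theorems then follow by blocking, by truncation, and by a substitute for Lemma \ref{L:share}, respectively.

\subsection{Proof of Theorem \ref{T:main}}\label{S:main}

By homogeneity we may take $M=1$. Lemma \ref{L:tree} and \eqref{eq:count} give the known bound
\[
|\kappa_r(S)|\le2^{r-1}r^{r-2}ND^{r-1}\le\tfrac12e^2\Theta\;r!\,(2eD)^{r-2}\sigma^2,\qquad r\ge2.
\]
Together with Lemma \ref{L:prelim} this shows that for all $r\ge2$,
\begin{equation}\label{eq:apriori}
|\kappa_r(S)|\le A\,r!\,a^{r-2}\sigma^2,\qquad a=4eD,\quad A=8e^2\min(D,\Theta)^4.
\end{equation}
We have left a spare factor $4$ in $A$ for later use. Lemma \ref{L:marc} yields \eqref{eq:main}, because
\[
\frac{128}{\pi}\,a\ln(48A)\le\frac{512e}{\pi}\,(\ln384+6)\,D\log\min(D,\Theta)\le b.
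\]

The passage from \eqref{eq:main} to the two inequalities is standard, see \cite{SS}. For $0<\lambda<1/b$ we have
\[
\ln\E e^{\pm\lambda S}\le\frac{\sigma^2\lambda^2}{2(1-b\lambda)}.
\]
Markov's inequality with $\lambda=t/(\sigma^2+bt)$ gives \eqref{eq:bern}.

Now put $\varepsilon=b/\sigma$ and let $|u|\le1/(4\varepsilon)$. By \eqref{eq:main}, $\E e^{iuS/\sigma}=\exp(-u^2/2+\theta)$, where $|\theta|\le\frac23\varepsilon|u|^3\le u^2/6$. Hence
\[
\big|\E e^{iuS/\sigma}-e^{-u^2/2}\big|\le\tfrac23\varepsilon|u|^3e^{-u^2/3}.
\]
By Esseen's smoothing inequality \cite[Section XVI.3]{F}, the left-hand side of \eqref{eq:BE} is at most
\[
\frac{2\varepsilon}{3\pi}\int_{\mathbb R}u^2e^{-u^2/3}\,du+\frac{96\,\varepsilon}{\pi\sqrt{2\pi}}\le14\varepsilon.
\]
The proof is complete.

\subsection{Proof of Theorem \ref{T:field}}

Tile $\Z^d$ by the cubes $mz+\{0,\dots,m-1\}^d$, $z\in\Z^d$, and add up the $X_v$ within each cube. The new variables have the same sum $S$ and are bounded by $m^dM$. Cubes with $\|z-z'\|_\infty\ge2$ are at $\ell^\infty$-distance greater than $m$. So the new family has a dependency graph with $D=3^d$. Theorem \ref{T:main} applies, and $5300\log3^d\le6000\,d$.

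\subsection{Proof of Theorem \ref{T:lind}}

Choose $\varepsilon_n\to0$ so slowly that \eqref{eq:lind} remains true with $\varepsilon=\varepsilon_n$. Put $M_n=\varepsilon_n\sigma_n/\ell_n$ and
\[
X'_{n,v}=X_{n,v}\mathbf 1_{\{|X_{n,v}|\le M_n\}}-\E X_{n,v}\mathbf 1_{\{|X_{n,v}|\le M_n\}},\qquad S_n'=\sum_vX'_{n,v}.
\]
Both $(X'_{n,v})_v$ and $(X_{n,v}-X'_{n,v})_v$ inherit the dependency graph. A vertex and its neighbours number at most $CD_n$, where $C=1$ in case (i) and $C=3^d$ in case (ii). Therefore
\[
\Var(S_n-S_n')\le CD_n\sum_v\E X_{n,v}^2\mathbf 1_{\{|X_{n,v}|>M_n\}}=o(\sigma_n^2).
\]
In particular $\Var S_n'\sim\sigma_n^2$. Since $|X'_{n,v}|\le2M_n$, Theorem \ref{T:main} in case (i) and Theorem \ref{T:field} in case (ii) give \eqref{eq:BE} for $S_n'$ with $b=O(\varepsilon_n\sigma_n)$. Hence $S_n'/\sigma_n$ converges to $\mathcal N(0,1)$, and so does $S_n/\sigma_n$.

\subsection{Proof of Theorem \ref{T:quant}}\label{S:quant}

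Let $\|\cdot\|$ be the operator norm. Define joint cumulants by \eqref{eq:cum}, respecting the order of the factors. They are multilinear, they satisfy \eqref{eq:mc} with products taken in increasing order, and $\kappa(S,\dots,S)$ is the $r$th cumulant of the law of $S$. The proof of Lemma \ref{L:tree} covers this setting. Section 6 uses only that lemma and Lemma \ref{L:share}, so it remains to find a substitute for the latter. As conditional expectations are not available, we use a Riesz product, as in the classical proof of Sidon's theorem on lacunary series.

For a block $B$ let
\[
q_0(B)=\sup\big\{|\E(SWS)|+|\E(SW)|^2:\ W=W^*\in\A_B,\ \E W=0,\ \|W\|\le1\big\}.
\]
Let $B_1,\dots,B_n$ be at pairwise distance at least $4$, and let $W_j$ be admissible in the definition of $q_0(B_j)$. Put $\beta_j=\E(SW_j)$ and $h=\prod_j(1+W_j)$. The factors of $h$ are positive and commute, so $h\ge0$. Moreover $\E h=1$.

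The expectation $\E(X_u\prod_{j\in J}W_j\,X_w)$ vanishes unless every $B_j$, $j\in J$, is touched by $u$ or $w$. Indeed, an untouched $W_j$ factors out and has mean zero. So only $|J|\le2$ contributes. If $u$ touches $B_i$ and $w$ touches $B_j$, $i\ne j$, then
\[
\E(X_uW_iW_jX_w)=\E(X_uW_i)\,\E(W_jX_w).
\]
Likewise $\E(X_u\prod_{j\in J}W_j)=0$ for $|J|\ge2$, and $\E(X_uW_j)=0$ unless $u$ touches $B_j$. Summing over $u$ and $w$ we get
\[
\E(Sh)=\sum_j\beta_j,\qquad
\E(ShS)=\sigma^2+\sum_j\E(SW_jS)+\sum_{i\ne j}\beta_i\overline{\beta_j}.
\]
The Cauchy--Schwarz inequality $|\E(Sh)|^2\le\E(ShS)\,\E h$ now reads
\[
\sum_j\big(|\beta_j|^2-\E(SW_jS)\big)\le\sigma^2.
\]
The numbers $\E(SW_jS)$ are real, and we may change the sign of each $W_j$. Hence $\sum_jq_0(B_j)\le\sigma^2$.

Put $q=4q_0$. Then Lemma \ref{L:share}(a) holds with $4\sigma^2$ in place of $\sigma^2$. Splitting an arbitrary centered $W\in\A_B$ into its real and imaginary parts gives
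\[
|\E(SWS)|\le2q(B)\|W\|,\qquad|\E(SW)|,\ |\E(WS)|\le\sqrt{q(B)}\,\|W\|,
\]
which replaces Lemma \ref{L:share}(b). Thus Lemma \ref{L:mixed} holds unchanged and Lemma \ref{L:prelim} holds with an additional factor $4$. This is still enough for \eqref{eq:apriori}. The rest of Section \ref{S:main} concerns only the law of $S$, so the theorem follows.

\appendix

\section{The tree bound}

\begin{proof}[Proof of Lemma \ref{L:tree}]
We follow \cite{FMN}. Write $H=H_x$, and for $I\subset\{1,\dots,r\}$ put $\mu(I)=\E\prod_{i\in I}X_{x_i}$, with the product in increasing order. We use only two facts: $|\mu(I)|\le1$, and $\mu(I)$ is the product of the values of $\mu$ on the connected components of $I$ in $H$.

Let $\mathcal C(I)$ be the set of partitions of $I$ into connected parts. For $\pi\in\mathcal C(I)$ put $\mu_\pi=\prod_{P\in\pi}\mu(P)$. Let $H/\pi$ be the simple graph on the parts, two parts being joined if an edge of $H$ joins them. Only the partition into components makes $H/\pi$ edgeless, so
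\[
\mu(I)=\sum_{\pi\in\mathcal C(I)}\mu_\pi\sum_{E\subset E(H/\pi)}(-1)^{|E|}.
\]
Group the parts of $\pi$ according to the components of the graph $(\pi,E)$ and compare with \eqref{eq:mc}. This gives
\[
\kappa(X_{x_1},\dots,X_{x_r})=\sum_{\pi\in\mathcal C(\{1,\dots,r\})}\mu_\pi\,\chi(H/\pi),
\]
where $\chi(K)=\sum_E(-1)^{|E|}$, the sum being over the edge sets of connected spanning subgraphs of $K$.

For a multigraph $K$ we have $\chi(K)=0$ if $K$ has a loop, and $\chi(K)=\chi(K-e)-\chi(K/e)$ for an edge $e$ which is not a loop. The number of spanning trees obeys the same recursion with a plus sign. By induction, $|\chi(K)|$ is at most the number of spanning trees of $K$.

It remains to count pairs consisting of $\pi$ and a spanning tree of $H/\pi$. Given such a pair, choose a spanning tree in each part, and mark one edge of $H$ representing each edge of the tree of $H/\pi$. The result is a spanning tree of $H$ with a marked set of edges, and it determines the pair. So there are at most $2^{r-1}T(x)$ pairs.
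\end{proof}

\section{Removing a prefactor from cumulant bounds}

The next lemma is a variant of the quantitative Marcinkiewicz theorems in \cite{MS,EF}. The reflection argument comes from \cite{MS}, and the last step is Rogosinski's coefficient bound for typically real functions.

\begin{lema}\label{L:marc}
Let $S$ be a bounded centered random variable with variance $\sigma^2$. Let $a>0$ and $A\ge1$ be such that $|\kappa_r(S)|\le A\,r!\,a^{r-2}\sigma^2$ for all $r\ge2$. Then
\[
|\kappa_r(S)|\le\frac{r!}2\Big(\frac{128}{\pi}\,a\ln(48A)\Big)^{r-2}\sigma^2,\qquad r\ge2.
\]
\end{lema}

\begin{proof}
After rescaling $S$ we may assume that $a=1/2$. The function $F(z)=\sum_{r\ge2}\kappa_r(S)z^r/r!$ is analytic for $|z|<2$ and satisfies $e^{F(z)}=\E e^{zS}$. For $|z|\le1$,
\[
|F'(z)|\le A\sigma^2\sum_{r\ge2}r2^{2-r}=6A\sigma^2=:L.
\]
The harmonic function $f=\operatorname{Re}F$ satisfies $f(x+iy)\le f(x)$, because $|\E e^{zS}|\le\E e^{xS}$ for $z=x+iy$.

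Fix $0<\eta\le1/4$. On the rectangle $|x|\le1/2$, $0\le y\le\eta$, consider the harmonic functions
\[
h(x,y)=f(x+iy)-f\big(x+i(2\eta-y)\big),\qquad
p(x,y)=2L\eta\,\cos\Big(\frac{\pi y}{2\eta}\Big)\frac{\cosh(\pi x/2\eta)}{\cosh(\pi/4\eta)}.
\]
Both are non-negative on the bottom side and vanish on the top side. On the vertical sides
\[
|h|\le2L(\eta-y)\le2L\eta\cos(\pi y/2\eta)=p.
\]
By the minimum principle $h+p\ge0$ in the rectangle, and therefore $\partial_y(h+p)\le0$ on the top side. There $\partial_yh=-2\operatorname{Im}F'(x+i\eta)$. So for $|x|\le1/4$,
\begin{equation}\label{eq:im}
\operatorname{Im}F'(x+i\eta)\ge-\frac{\pi L}{2}\,\frac{\cosh(\pi/8\eta)}{\cosh(\pi/4\eta)}\ge-\pi Le^{-\pi/(8\eta)}.
\end{equation}

Put $\varrho=\pi/(16\ln(48A))<1/4$. For $\eta\le\varrho$ the number $s=\pi/(8\eta)$ satisfies $s\ge2\ln(48A)$. Hence $48Ase^{-s}\le48Ae^{-s/2}\le1$, which means that $\pi Le^{-s}\le\sigma^2\eta$. By \eqref{eq:im}, the function
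\[
g(z)=F'(z)+\sigma^2z=\sum_{n\ge1}g_nz^n
\]
has non-negative imaginary part on the upper half of the circle $|z|=\varrho$. Its coefficients are real, with $g_1=2\sigma^2$ and $g_n=\kappa_{n+1}(S)/n!$ for $n\ge2$. We have
\[
g_n\varrho^n=\frac2\pi\int_0^\pi\operatorname{Im}g(\varrho e^{i\theta})\sin(n\theta)\,d\theta,
\]
and $|\sin n\theta|\le n\sin\theta$ on $[0,\pi]$. Consequently $|g_n|\varrho^n\le ng_1\varrho$. For $r\ge3$ this gives
\[
|\kappa_r(S)|\le2\,r!\,\varrho^{2-r}\sigma^2\le\frac{r!}2\Big(\frac4\varrho\Big)^{r-2}\sigma^2.
\]
Since $4/\varrho=\frac{128}{\pi}a\ln(48A)$ for $a=1/2$, and the case $r=2$ is an equality, the lemma follows.
\end{proof}

\end{document}
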